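\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathbf m}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\Sl}{\underline S}
\newcommand{\Su}{\overline S}
\newcommand{\sm}{\setminus}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1: #2.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Ryu--Takayanagi formula at fixed bond dimension]
{The Ryu--Takayanagi formula at fixed bond dimension for Haar random tensor networks and monitored circuits}
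\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the boundary state of a planar network of Haar random tensors, sampled by the Born rule. The bond dimension $D$ is large but fixed, and the linear size $L$ tends to infinity. For every polygon and every finite union $A$ of boundary arcs, we prove that the von Neumann entropy of $A$, divided by $L$, converges to the length of a minimal cut. Length is measured in a deterministic norm, which is given by a cell formula and differs from the count of cut bonds. We then prove the same formula for weakly monitored Haar random circuits of large fixed local dimension.
\end{abstract}

\maketitle

\section{Introduction}

According to Ryu and Takayanagi \cite{RT}, the entanglement entropy of a boundary region in a holographic theory is proportional to the area of a minimal surface in the bulk. Hayden, Nezami, Qi, Thomas, Walter and Yang \cite{HNQ} showed that random tensor networks obey such a law when their bond dimension diverges.

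On the square lattice the model is the following. Each edge carries a maximally entangled pair of $D$-dimensional systems (qudits). At each vertex of a region $L\Omega$, the four incident qudits are measured in a Haar random basis. This leaves a pure state on the edges sticking out of $L\Omega$. Let $S_L(A)$ be the von Neumann entropy, in base $D$, of the edges along a part $A$ of $\partial\Omega$. For fixed $L$ and $D\to\infty$, it tends to the least number of edges separating $A$ from the rest of the boundary.

The physically natural limit is the opposite one, $L\to\infty$ with $D$ fixed. Replica computations \cite{VPYL} predict that the entropy is then the free energy of a domain wall. For large $D$ a minimal cut formula should therefore survive, with a renormalised line tension. The same picture, known as the entanglement membrane \cite{JHN}, is the accepted description of the volume-law phase of monitored circuits \cite{SRN,JYVL,LVF}. On the rigorous side, networks with general link states are treated in \cite{CLPWW}, again for diverging bond dimension. The work closest to ours is that of McGinley, Ho and Malz \cite{MHM}. They consider Born-sampled networks at constant $D$, and bound the entropy from below by the free energy of self-avoiding walks. This gives the order $L$, but neither the existence of $\lim S_L(A)/L$ nor its dependence on $\Omega$ and $A$.

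Our first main result, Theorem \ref{thm:main}, settles both points. If $D$ exceeds an absolute constant, there is a norm $\tau$ on $\R^2$ such that
\begin{equation}\label{eq:intro}
\frac{S_L(A)}{L}\longrightarrow \min_\pi\sum_i d_\tau(p_i,q_{\pi(i)}).
\end{equation}
Here $p_i$ and $q_i$ are the initial and final points of the arcs of $A$, $\pi$ runs over permutations, and $d_\tau$ is the geodesic distance in $\Omega$ for the norm $\tau$. Our second main result, Theorem \ref{thm:mon}, gives \eqref{eq:intro} for monitored circuits.

We define $\tau$ by a cell formula on oriented squares with a straight interface, and get the upper bound by tiling a cut with such squares. This is the usual construction in the homogenisation of surface energies; see for instance \cite{Mar}. The lower bound is harder, because entropy is not the minimum of a local energy. We prove it by calibration, that is, with a flow as in \cite{FH}. Strong subadditivity shows that every region carries every constant flow compatible with $\tau$. We then have to glue regions carrying different flows, by an analogue of the fundamental estimate of $\Gamma$-convergence \cite{DM}. A direct decoupling bound loses an amount proportional to the \emph{length} of the seam, which is as large as the entropy itself. We instead close the seam piece by piece, and lose only an amount proportional to its \emph{width}.

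The proof uses the spectral entropy rates of \cite{BD} and the random measurements of \cite{HOW}. It also uses the splitting of a measurement into its mean and a centred part \cite{CW,CGB}, which was combined with domain walls in \cite{MHM}. Since entanglement spectra are not flat, several overlapping marginals must be smoothed at once. The general simultaneous smoothing conjecture of \cite{DF} is false \cite{Col}; we prove a special case that suffices (Lemma \ref{lem:smooth}).

We do not treat higher dimensions, or bond dimensions near the critical one. We also rely on the Born weight, so the ensemble of unweighted independent tensors is not covered.

\subsection*{Outline of the paper}
Section \ref{s:setting} fixes the notation and Section \ref{s:main} states the main result. Section \ref{s:cell} studies the cell formula, and Section \ref{s:cal} treats nearly constant flows. The fundamental estimate is proved in Section \ref{s:fund}, and Theorem \ref{thm:main} in Section \ref{s:proof}. Section \ref{s:mon} deals with monitored circuits. The Appendix contains two lemmas on entropy rates.

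\section{Setting of the problem and preliminaries}\label{s:setting}

\subsection{Notation}
\begin{enumerate}[label=(\alph*)]
\item Logarithms are in base $D$. We set $n:=D^4$ and $\e:=\log 2$, and always assume $12\e\le\frac12$. The letter $C$ denotes absolute constants.
\item On $\R^2$, $|\cdot|$ is the Euclidean norm and $|\cdot|_1$ the $\ell^1$ norm. On operators, $\|\cdot\|_p$ is the Schatten norm.
\item The \emph{legs} of a finite set $V\subset\Z^2$ are the edges with exactly one end in $V$. We identify edges with their dual edges. A set is \emph{$*$-connected} if it is connected when diagonal steps are allowed. If $V$ is connected and $\Z^2\sm V$ is $*$-connected, the legs form a circuit. Two consecutive legs are then sides of one unit square, and their inner ends are joined in $V$ along that square.
\item A \emph{polygonal set} $G$ is the interior of a finite union of triangles. We orient $\partial G$ with $G$ on the left. A \emph{boundary region} is a finite union $T$ of arcs of $\partial G$, up to finitely many points. For a Lipschitz function $\phi$ we put $\phi(T):=\int_T d\phi$.
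\item We let $G_L:=LG\cap\Z^2$, where a point $v\in L\partial G$ is included if $v+(t,t^2)\in LG$ for all small $t>0$. A boundary region $T$ also stands for the set of legs of $G_L$ meeting $LT$.
\item For a unit vector $e$, $Q^e_t(x)$ is the square with centre $x$, side $t$ and two sides parallel to $e$. Its \emph{midline} is the oriented line $x+\R e$.
\end{enumerate}

\subsection{Setting of the problem}
Every edge has a qudit at each end, and the two are in the Bell state $\Phi=D^{-1/2}\sum_i|ii\rangle$. Each vertex $v$ thus holds a space $\mathbb C^n$. Let $\xi_v$ be independent Haar unit vectors in these spaces, and let $\E$ denote their expectation. Then $P_v:=n|\xi_v\rangle\langle\xi_v|$ satisfies $\E P_v=I$. The network on $V$ is the vector
\[
\psi_V:=\Big(\bigotimes_{v\in V}\sqrt n\,\langle\xi_v|\Big)\bigotimes_{\text{edges meeting }V}\Phi ,
\]
which lives on the outer ends of the legs. We have $\E\|\psi_V\|^2=1$. The \emph{Born law} is the law with density $\|\psi_V\|^2$, and entropies refer to $\psi_V/\|\psi_V\|$. Using Gaussian tensors, weighted in the same way, gives the same normalised state.

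Let $\m(Q^e_t(x))$ be the Born mean of the entropy, in the network on $Q^e_t(x)$, of the legs whose outer ends lie to the right of the midline. We set
\begin{equation}\label{eq:cell}
\tau(e):=\liminf_{t\to\infty}\ \inf_{x\in\R^2}\frac{\m(Q^e_t(x))}{t},
\end{equation}
and extend $\tau$ to $\R^2$ by positive homogeneity. The function $\tau$ is even, because the state is pure. For a finite union of segments $\Sigma$, we write $\tau(\Sigma)$ for the sum of their $\tau$-lengths.

The formula for the second moment of a Haar vector gives, for a Hermitian operator $X$ on $v$ and other systems,
\[
\E\|\tr_v(P_vX)\|_2^2=\tfrac n{n+1}\big(\|\tr_vX\|_2^2+\|X\|_2^2\big).
\]
Consequently, in any dimension $n$,
\begin{equation}\label{eq:one}
\E\|\tr_v(P_vX)\|_2\le\|\tr_vX\|_2+\|X\|_2,\qquad \E\|\tr_v((P_v-I)X)\|_2\le\|X\|_2 .
\end{equation}

\subsection{Entropy rates}
Let $\psi=\psi_L$ be a sequence of random multipartite vectors with $\E\|\psi\|^2=1$, and let $\rho_T$ be the marginal of $|\psi\rangle\langle\psi|$ on a subsystem $T$. Sample $\psi$ with density $\|\psi\|^2$, pick an eigenvalue $\mu$ of $\rho_T/\|\psi\|^2$ with probability $\mu$, and put $K_T:=-L^{-1}\log\mu$. Define
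\[
\Sl(T):=\sup\{b:\Pr(K_T\le b)\to0\},\qquad \Su(T):=\inf\{b:\Pr(K_T\le b)\to1\}.
\]
For $\psi=\psi_{G_L}$ we write $\Sl(G,T)$ and $\Su(G,T)$. In this case $K_T$ is uniformly integrable, since $\Pr(K_T>L^{-1}\log\dim T+t)\le D^{-tL}$.

Let $\|X\|_{(b)}$ be the sum of the $\lfloor D^{bL}\rfloor$ largest singular values of $X$. This is a seminorm, and for $\delta>0$
\begin{gather}
\|X\|_{(b)}\le\min\{\|X\|_1,\ D^{bL/2}\|X\|_2\},\label{eq:kf}\\
\Pr(K_T\le b)\le\E\|\rho_T\|_{(b)}\le\Pr(K_T\le b+\delta)+D^{-\delta L}.\notag
\end{gather}
So both rates can equally be defined through $\E\|\rho_T\|_{(b)}$. We write $\tilde\psi\approx\psi$ if $\E\|\tilde\psi-\psi\|^2\to0$. Such a replacement changes $\E\|\rho_T\|_{(b)}$ by $o(1)$. If $b<\Sl(T)$, then $\Pi\psi\approx\psi$, where $\Pi$ projects on the eigenvalues of $\rho_T$ not exceeding $D^{-bL}\|\psi\|^2$. We call this \emph{truncating $T$ at level $b$}.

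A \emph{measurement} of a subsystem is a random operator $M$ from it to a new, possibly trivial, system. It is independent of $\psi$ and satisfies $\E M^*M=I$. Measurements preserve the relation $\approx$. Passing from $\psi_V$ to $\psi_{V\cup Z}$ is a measurement of the legs of $V$ that enter $Z$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=$(\roman*)$]
\item A subsystem and its complement have the same rates. Adding to $T$ a system of dimension $D^{aL+o(L)}$ changes them by at most $a$.
\item For a product of two independent vectors, $\Sl_1+\Sl_2\le\Sl\le\Sl_1+\Su_2$.
\item A measurement acting within $T$, or within its complement, increases neither rate. If the measured system has dimension $D^{aL+o(L)}$, then $\Sl(T)$ decreases by at most $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $\|\rho_T\|_{(b)}$ is the largest squared overlap of $\psi$ with a unit vector of Schmidt rank at most $D^{bL}$. Moving a system across the cut multiplies Schmidt ranks by at most its dimension, which gives (i). In (ii) the variables $K_T$ add.

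In (iii) we may assume that $M$ acts on the complement. The new marginal has mean $\rho_T$, so the first claim is Jensen's inequality. The new marginal is also at most $\|M\|_\infty^2\rho_T$, and $\E\|M\|_\infty^2\le D^{aL+o(L)}$. Truncating $T$ beforehand gives the second claim.
\end{proof}

\begin{remark}
By Lemma \ref{lem:basic}, $\Sl(G,T)$ does not change if boundedly many vertices or legs are altered. We do this tacitly near corners, so that lattice sets have the same connectivity properties as the polygonal sets they approximate.
\end{remark}

\section{Statement of the main result}\label{s:main}

Let $\Omega$ be a simple polygon, not necessarily convex. Let $d_\tau$ be the infimum of the $\tau$-lengths of polygonal paths in $\overline\Omega$ with given endpoints. For a boundary region $A$ whose arcs run from $p_i$ to $q_i$, set
\[
\M(\Omega,A):=\min_\pi\sum_i d_\tau(p_i,q_{\pi(i)}).
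\]

\begin{theorem}[Ryu--Takayanagi formula]\label{thm:main}
There is an absolute constant $D_0$ with the following property. For every $D\ge D_0$, the function $\tau$ in \eqref{eq:cell} is a norm, and
\begin{equation}\label{eq:bounds}
\Big(1-\frac{12}{\log_2D}\Big)|z|_1\le\tau(z)\le|z|_1,\qquad \tau(1,1)<2 .
\end{equation}
For every simple polygon $\Omega$ and every boundary region $A$,
\begin{equation}\label{eq:main}
\Sl(\Omega,A)=\Su(\Omega,A)=\M(\Omega,A).
\end{equation}
In particular, $S_L(A)/L\to\M(\Omega,A)$ in $L^1$ of the Born law.
\end{theorem}

The last claim follows from \eqref{eq:main}, because $S_L(A)/L$ is the conditional mean of the uniformly integrable variable $K_A$. The strict inequality in \eqref{eq:bounds} shows that counting bonds gives the wrong leading term at every fixed $D\ge D_0$.

For two arcs we obtain the holographic transition of the mutual information.

\begin{corollary}
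Let $D\ge D_0$ and let $A_1,A_2$ be disjoint arcs of $\partial\Omega$. Then $L^{-1}\big(S_L(A_1)+S_L(A_2)-S_L(A_1\cup A_2)\big)$ converges to
\[
\big[d_\tau(p_1,q_1)+d_\tau(p_2,q_2)-d_\tau(p_1,q_2)-d_\tau(p_2,q_1)\big]_+ .
\]
\end{corollary}

\section{Domain walls and the cell formula}\label{s:cell}

We begin with a bound in terms of domain walls, in the spirit of \cite{MHM}. Its point is that no factor depends on the volume.

Let $Z\subset\Z^2$ be finite, and split its legs into $k$ \emph{inputs} and the remaining \emph{free legs}. Internal edges and free legs carry Bell pairs, and the outer end of each free leg has a label $0$ or $1$. The inner ends of the inputs, together with two further systems $A$ and $B$, are in a fixed vector $\omega$ with $\|\omega\|\le1$. We denote its marginals by subscripts.

Let $Z_0,Z_1\subset Z$ be disjoint sets such that $(\Z^2\sm Z)\cup Z_0\cup Z_1$ is $*$-connected. Multiply the density operator of the whole system by $I$ at the vertices of $Z_0$, by $P_v-I$ at those of $Z_1$, and by $P_v$ at the other vertices of $Z$. Trace out everything except $A$ and the free legs labelled $1$. Call the result $X(Z_0,Z_1)$.

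A \emph{labelling} is a map $u\colon Z\to\{0,1\}$ with $u=i$ on $Z_i$. Its \emph{wall} $\Gamma_u$ consists of the internal edges and free legs whose two ends have different labels. An input takes the label of its vertex, and $U_u$ is the set of inputs labelled $1$. A \emph{switch} is a point between consecutive legs with different labels. The wall decomposes into loops and non-crossing arcs, and the arcs join the switches in pairs.

\begin{lemma}\label{lem:wall}
We have
\[
\E\|X(Z_0,Z_1)\|_2\le\max_u\ 2^{k+6|\Gamma_u|}\,D^{-|\Gamma_u|/2}\,\|\omega_{A\cup U_u}\|_2 .
\]
\end{lemma}

\begin{proof}
To \emph{open} a vertex means to drop its operator, and then either trace the vertex out (label $0$) or keep it (label $1$). By \eqref{eq:one}, the mean $2$-norm is at most the sum of the two resulting ones. At a vertex of $Z_i$ only the label $i$ is needed.

First open $Z_0\cup Z_1$, and then all vertices having an input. Now repeat the following. If a component of the unopened set has legs with both outer labels, pick two consecutive such legs with different labels, and open the inner end of one of them. This makes sense because the complement of each component stays $*$-connected. We obtain a finite binary tree.

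At a leaf, each unopened component $Y$ sees a single label. Giving it that label defines a labelling $u$. The component contributes the factor $\|\psi_Y\|^2$, which has mean $1$. Each wall edge contributes $D^{-1/2}$. So the leaf has value $D^{-|\Gamma_u|/2}\|\omega_{A\cup U_u}\|_2$.

Every vertex opened in the repeated stage lies on a unit square with a side in $\Gamma_u$. Hence the leaf has depth at most $k+6|\Gamma_u|$. The claim follows from $\sum_{\rm leaves}2^{-\rm depth}=1$.
\end{proof}

Without inputs, Lemma \ref{lem:wall} and \eqref{eq:kf} give, for simply connected $G$,
\begin{equation}\label{eq:coarse}
\Sl(G,T)\ge(1-12\e)\liminf_{L\to\infty}\ \min_u|\Gamma_u|/L .
\end{equation}

\begin{proposition}[Upper bound]\label{prop:ub}
If $E\subset G$ are polygonal sets, then
\[
\Su(G,\partial E\cap\partial G)\le\tau(\partial E\cap G).
\]
\end{proposition}

\begin{proof}
Fix $\delta>0$. Take a side of $\partial E\cap G$, with direction $e$ chosen so that $E$ is on its right. Pick $t>1/\delta$ and $x$ with $\m(Q^e_t(x))\le(\tau(e)+\delta)t$. Along the dilated side place integer translates of $Q^e_t(x)$, centred within distance $1$ of points spaced $t+10$ apart. Leave out a bounded length at both ends. No two of these cells are adjacent.

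Perturb $LE$ so that its boundary follows the midlines of the cells. Label the vertices outside the cells by the indicator function of the perturbed set, and the legs of $G_L$ by that of $\partial E\cap\partial G$. Now measure only the vertices in the cells. The state is a product of independent cell vectors and Bell pairs. At most $C$ Bell pairs per cell, and $O(1)$ others, join different labels. By the law of large numbers, the systems labelled $1$ have $\Su\le\tau(\partial E\cap G)+C\delta\,\mathcal H^1(\partial E)$. Measure the remaining vertices and apply Lemma \ref{lem:basic}(iii).
\end{proof}

\begin{proposition}[Straight cuts]\label{prop:flat}
The function $\tau$ is a norm satisfying \eqref{eq:bounds}. Let $G$ be a polygonal set, and $H$ a half-plane whose boundary contains no side of $G$. Then
\[
\Sl(G,\partial G\cap H)=\Su(G,\partial G\cap H)=\tau(G\cap\partial H).
\]
\end{proposition}

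\begin{proof}
First let $G=Q$ be a square with midline $\partial H$, and put $a:=\tau(Q\cap\partial H)$. By \eqref{eq:cell}, $K_{\partial Q\cap H}$ has mean at least $a-o(1)$. By Proposition \ref{prop:ub}, $\Su\le a$. Uniform integrability then forces $\Sl=a$.

For general $G$, take such a square $Q\supset\overline G$. Label by $H$, and measure only $G_L$ and a row of cells along $\partial H\cap Q\sm\overline G$. Lemma \ref{lem:basic}(ii),(iii) gives
\[
a\le\Sl(G,\partial G\cap H)+\tau(\partial H\cap Q\sm\overline G).
\]
Together with Proposition \ref{prop:ub}, this proves the formula.

Applying Proposition \ref{prop:ub} in $Q$ to a fine zigzag around the midline gives $\tau(z+z')\le\tau(z)+\tau(z')$. Measuring no vertex gives $\tau\le|\cdot|_1$, and \eqref{eq:coarse} gives the lower bound in \eqref{eq:bounds}. Finally, measure only the vertices $(i,i)$. This bounds $\tau(1,1)$ by the mean entropy of two of the four qudits of a Haar vector, which is less than $2$.
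\end{proof}

\section{Calibrations}\label{s:cal}

\begin{definition}
A polygonal set $G$ \emph{carries} a Lipschitz function $\phi$ \emph{with defect $\beta$} if $\Sl(G,T)\ge\phi(T)-\beta$ for every boundary region $T$. If $\beta=0$ we just say that $G$ carries $\phi$.
\end{definition}

One should think of $\phi$ as a stream function, and of $\phi(T)$ as the flux through $T$.

\begin{remark}\label{rem:carry}
Passing to complements shows that $G$ also carries $-\phi$, with the same defect. Moreover, let $G\subset G'$ and $|\nabla\phi|\le C$ on $G'\sm\overline G$. By Lemma \ref{lem:basic}(i),(iii), $G'$ carries $\phi$ with defect $\beta+C\,\mathcal H^1(\partial(G'\sm\overline G))$.
\end{remark}

Let $\K:=\{\sigma:\sigma\cdot z\le\tau(z)\text{ for all }z\}\subset[-1,1]^2$. The next proof adapts the greedy bound for submodular functions \cite{Ed}.

\begin{proposition}\label{prop:lin}
Every polygonal set $G$ carries $\phi(z)=\sigma\cdot z$ for every $\sigma\in\K$.
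\end{proposition}

\begin{proof}
The set of $\sigma$ for which this holds is closed and convex. It therefore suffices to treat $\sigma=\nabla\tau(e)$, where $e$ is a point of differentiability that is parallel to no side of $G$. Indeed such $e$ are dense, so these gradients have closed convex hull $\K$.

Put $f:=\Sl(G,\cdot)-\phi$ and $\bar f:=\Su(G,\cdot)-\phi$. Let $H_i$ be an increasing sequence of half-planes, lying to the right of lines of direction $e$ spaced $h$ apart. Let $F_i:=\partial G\cap H_i$. Since $\sigma\cdot e=\tau(e)$, Proposition \ref{prop:flat} gives $f(F_i)=\bar f(F_i)=0$.

Given $T$, set $T_i:=F_{i-1}\cup(F_i\cap T)$ and $T_i':=F_{i-1}\cup(F_i\sm T)$. Apply strong subadditivity (Lemma \ref{lem:ssa}) to the pairs $(T\cup F_{i-1},F_i)$ and $(T_i,T_i')$. We get
\[
f(T\cup F_{i-1})\ge f(T\cup F_i)+f(T_i),\qquad f(T_i)\ge-\bar f(T_i').
\]
Summing over $i$ yields $f(T)\ge-\sum_i\bar f(T_i')$.

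Fix $a>0$. Suppose that the strip $H_i\sm H_{i-1}$ is at distance at least $a$ from the corners of $G$ and the endpoints of $T$. It then meets $G$ in trapezoids, and each lateral side is either contained in $T_i'$ or disjoint from it. So $T_i'$ is cut off by one chord in each trapezoid. The chords are vectors $z=te+O(h)$, with $t$ bounded below in terms of $a$. By Proposition \ref{prop:ub} and differentiability,
\[
\bar f(T_i')\le\sum_z(\tau(z)-\sigma\cdot z)=o(h),
\]
uniformly in $i$. There are $O(1+a/h)$ other strips meeting $G$, and for these $\bar f(T_i')=O(h)$ by Lemma \ref{lem:basic}(i). Letting $h\to0$ and then $a\to0$ gives $f(T)\ge0$.
\end{proof}

\begin{corollary}\label{cor:near}
Let $0<\delta<1$, and let $G$ be a polygonal set with simply connected components. Suppose that on each component $|\nabla\phi-\sigma|\le\delta/2$ for some constant $\sigma\in(1-\delta)\K$. Then $G$ carries $\phi$.
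\end{corollary}

\begin{proof}
By Lemma \ref{lem:basic}(ii) we may assume that $G$ is connected. Write $\phi=\phi_0+\phi_1$, with $\phi_0(z)=\sigma\cdot z$. Proposition \ref{prop:lin} gives $\phi_0(T)\le(1-\delta)\Sl(G,T)$.

Along a subsequence, the rescaled arcs of the minimal walls in \eqref{eq:coarse} converge to paths in $\overline G$. These join the initial points of $T$ to its final points, and have total length at most $2\Sl(G,T)$. Hence $\phi_1(T)\le\delta\,\Sl(G,T)$.
\end{proof}

\section{The fundamental estimate}\label{s:fund}

Fix orthonormal coordinates $(s,y)$, a width $r>0$ and an integer $m\ge20$. Define rectangles and \emph{tents} by
\begin{gather*}
R[a,b]:=[ar,br]\times[-r,r],\\
\Xi_j:=\big\{|s-jr|\le2r,\ |y|\le r+\tfrac1{10}(2r-|s-jr|)\big\}.
\end{gather*}
A set of integers $J$, possibly empty, is \emph{$j$-admissible} if $J\subset[j+5,m-5]$ and its elements are at least $5$ apart. We put
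\[
G(j,J):=G\sm\Big(R[j,m]\cup\bigcup_{i\in J}\Xi_i\Big).
\]

\begin{proposition}[Fundamental estimate]\label{prop:fund}
There are absolute constants $\eta>0$ and $D_0$ such that the following holds for $D\ge D_0$. Let $G$ be a polygonal set containing $(0,mr)\times(-2r,2r)$. Suppose that $|\nabla\phi|\le2$ and $|\partial_s\phi|\le\eta$ on this rectangle, and that $|\nabla\phi|\le\eta$ on $R[0,m]$. If $G(0,J)$ carries $\phi$ with defect $\beta$ for every $0$-admissible $J$, then $G$ carries $\phi$ with defect $\beta+Cr$.
\end{proposition}

The essential point is that $C$ does not depend on $m$.

\begin{proof}
Set $\ell:=r/40$ and $\lambda:=\ell/8$. We take $\eta$ small, and then $D_0$ so large that $\e\le\eta$. The constants $C$ do not depend on $\eta$.

\step1{the induction}
Let $\Lambda_j:=\partial G(j,J)\cap R[j,j+2]$ be the tip of the slit. We claim that, after increasing $\beta$ once by $Cr$, the following holds for all $j\le m-5$, all $j$-admissible $J$ and all boundary regions $T$:
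\begin{align}
\Sl(G(j,J),T)&\ge\phi(T)-\beta-\lambda,\label{eq:Ha}\\
\Sl(G(j,J),T)&\ge\phi(T)-\beta\qquad\text{if }\Lambda_j\cap T=\emptyset\text{ or }\Lambda_j\subset T.\label{eq:Hb}
\end{align}
Remark \ref{rem:carry} gives the claim for $j\le5$. It also deduces the proposition from the case $j=m-5$.

So let $j\ge6$, and assume the claim for smaller indices. Fix $V:=G(j,J)$ and $T$, and put $F:=\phi(T)-\beta$. We use one of two smaller sets:
\[
V':=G(j-2,J)\ \text{ for \eqref{eq:Ha}},\qquad V':=G(j-5,J\cup\{j\})\ \text{ for \eqref{eq:Hb}}.
\]
In the second case we may assume $\Lambda_j\cap T=\emptyset$, by passing to the complement and to $-\phi$. In both cases $Z:=V\sm\overline{V'}$ is a simple polygon of fixed shape and size $r$, and $Z_L$ has at most $40rL$ legs. Those on $\partial Z\cap V$ are the inputs. The others are free, and are labelled by $T$. Let $A:=T\cap\partial V'$, and let $B$ be the rest of $\partial V\cap\partial V'$.

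Divide $\partial Z\cap V\subset\partial V'$ into arcs of length at most $\eta^2r$, called \emph{blocks}. We apply Lemma \ref{lem:smooth} to $\psi:=\psi_{V'_L}$, using \eqref{eq:Ha} for $V'$. It gives a vector $\omega$ that depends only on the tensors in $V'_L$, with $\|\omega\|\le1$ and $\|\psi\|\,\omega\approx\psi$. For a set $U$ of inputs, put $\Theta(U):=-L^{-1}\log\|\omega_{A\cup U}\|_\infty$. Since $|\phi(A)-\phi(T)|\le2\eta r$, the lemma gives
\begin{equation}\label{eq:Th}
\Theta(U)\ge F-\lambda+\phi(U)-C\eta r\qquad\text{for all unions of blocks }U.
\end{equation}
Adding or removing one input changes $\Theta$ by at most $1/L$.

From now on we condition on $\omega$; all estimates are uniform in it. For a labelling $u$ of $Z_L$, let $\gamma:=|\Gamma_u|/L$ and
\[
\val(u):=\Theta(U_u)+\gamma-2\e(40r+6\gamma).
\]
We have $\|\omega_{A\cup U}\|_2\le\|\omega_{A\cup U}\|_\infty^{1/2}$. Hence Lemma \ref{lem:wall} and \eqref{eq:kf} give
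\begin{equation}\label{eq:val}
\E\|X(Z_0,Z_1)\|_{(b)}\le\max_uD^{(b-\val(u))L/2}.
\end{equation}

\step2{rounding a wall}
All lengths in this step are divided by $L$. If $\gamma\ge100r$, then $\Theta(U_u)\ge\Theta(\emptyset)-40r$ gives $\val(u)\ge F+r$. This is better than the bounds needed below, so we assume $\gamma<100r$.

Each arc of $\Gamma_u$ joins two switches. Its \emph{interval} is the shorter part of the circuit of legs between them. Call the arc \emph{narrow} if its interval has length at most $\eta r$, and \emph{wide} otherwise. Let $\gamma_1$ be the total length of the wide arcs. Let $\gamma_2$ be the total length of the loops, and of the narrow arcs longer than $2\eta r$.

For each narrow arc in turn, flip the labels of the legs in its interval. This removes its two switches. The narrow intervals near corners of $Z$ together cover a length at most $C\eta r$. Any other narrow interval is a monotone lattice path, so it is no longer than its arc. The legs that change label thus have total length at most $\gamma-\gamma_1-\frac12\gamma_2+C\eta r$.

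Since $Z$ has a fixed shape, the interval of a wide arc is at most $C$ times as long as the arc. In particular there are at most $C/\eta$ wide arcs. We can therefore make the labels constant on blocks by a further change of length $C\eta r$. We obtain a union of blocks $U$ with
\begin{equation}\label{eq:round}
\val(u)\ge\Theta(U)+\gamma_1+\tfrac12\gamma_2-C\eta r .
\end{equation}
It has two further properties.
\begin{enumerate}[label=(\alph*)]
\item $U$ differs from the empty set, or from the set of all inputs, by a length at most $C\gamma_1+C\eta r$.
\item If all free legs have label $0$, then $|\phi(U)|\le\sum|\phi(p)-\phi(q)|+C\eta r$. The sum runs over the pairs of endpoints of the wide arcs.
\end{enumerate}
For (b), note that the arcs do not cross, so the two ends of an arc are switches of opposite sign.

\step3{proof of \eqref{eq:Ha}}
Here $\overline Z=R[j-2,j]$, so $|\phi(U)|\le C\eta r$ for every $U$. The inputs form exactly $\Lambda_{j-2}$. By \eqref{eq:Hb} for $V'$, we may also truncate $A$ and $B$ at level $F-C\eta r$. Projections acting on $A$ or on $B$ do not decrease any $\Theta(U)$. So we may assume, besides \eqref{eq:Th}, that $\Theta\ge F-C\eta r$ on the empty set and on the set of all inputs.

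Now \eqref{eq:round} and (a) give, for an absolute constant $C_1$,
\[
\val(u)\ge F-C\eta r+\max\{\gamma_1-\lambda,\,-C_1\gamma_1\}\ge F-\lambda+\frac{\lambda}{1+C_1}-C\eta r .
\]
For small $\eta$ this is at least $F-\lambda$. By \eqref{eq:val}, $\E\|X(\emptyset,\emptyset)\|_{(b)}\to0$ for every $b<F-\lambda$. This is \eqref{eq:Ha}.

\step4{walls are costly in the second case}
In the second case we claim that
\begin{equation}\label{eq:half}
|\phi(p)-\phi(q)|\le\tfrac12|p-q|\qquad\text{for }p,q\in\partial Z\cap V .
\end{equation}
The upper and lower boundaries of $Z$ are graphs over the $s$-axis, of slope at most $\frac1{10}$. Along each of them $\phi$ is $(\eta+\frac15)$-Lipschitz in $s$. On $R[j-5,j+2]$ it is $\eta$-Lipschitz. All remaining pairs have $|p-q|\ge2r$, while the oscillation of $\phi$ on $Z$ is at most $\frac45r+8\eta r\le r$. This proves \eqref{eq:half}.

All free legs now have label $0$. So (b) and \eqref{eq:half} give $|\phi(U)|\le\frac12\gamma_1+C\eta r$. By \eqref{eq:Th} and \eqref{eq:round}, every labelling satisfies
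\begin{equation}\label{eq:gain}
\val(u)\ge F-\lambda+\tfrac12\min\{\gamma_1+\gamma_2,\,r\}-C\eta r .
\end{equation}

\step5{proof of \eqref{eq:Hb}}
Let $b<F$, and let $Q\subset Z_L$ be the lattice version of $R[j-1,j]$. Its distance from the inputs exceeds $2\ell L$. We will show that
\begin{equation}\label{eq:lossless}
\E\|X(\emptyset,\emptyset)\|_{(b)}\le\E\|X(Q,\emptyset)\|_{(b)}+o(1).
\end{equation}
Up to the replacement of $\psi$ by $\|\psi\|\omega$, these two operators are the marginals on $T$ of the networks on $V$ and on $G(j-1,J)$. Since $T\cap\Lambda_{j-1}=\emptyset$, \eqref{eq:Hb} then follows from the same statement for $j-1$.

We measure the vertices of $Q$ one at a time, in decreasing order of their graph distance, within $Q$, from the slit $R[j,m]$. Let $x$ be the current vertex, and $Z_0$ the set of those that come after it. Then $x$ has a neighbour $x'$ that lies in the slit, or is joined to it through $Z_0$. Put
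\[
\rho:=X(Z_0,\emptyset),\quad \rho':=X(Z_0\cup\{x\},\emptyset),\quad z:=\tr\rho,\quad z':=\tr\rho',\quad \Delta:=z'\rho-z\rho' .
\]
Both $\rho$ and $\rho'$ are positive, $\rho'$ is the mean of $\rho$ over $\xi_x$, and $z\le nz'$. Hence $\|\Delta\|_{(b)}\le2nz'^2$. Writing $\rho=(z\rho'+\Delta)/z'$, we find
\begin{equation}\label{eq:sqrt}
\E\|\rho\|_{(b)}\le\E\|\rho'\|_{(b)}+\sqrt{2n}\;\E\|\Delta\|_{(b)}^{1/2}.
\end{equation}

For $W\subset Z_L\sm Z_0$, let $X_W:=X(Z_L\sm W,W)$. Expanding $P_v=I+(P_v-I)$ gives
\[
\Delta=\sum_{W,W'}\big(1_{x\in W}-1_{x\in W'}\big)\,X_W\,\tr X_{W'} .
\]
We keep only the pairs with $x\in W\cup W'$. Let $Y$ be the component of $x$ in $W\cup W'$. The edge $xx'$ lies on the outer boundary circuit of $Y$, because $x'$ is joined to the exterior of $Z_L$ outside $Y$. Follow this circuit from $xx'$ for $\lceil\ell L\rceil$ edges.

Suppose that the circuit closes up before that. Then $Y$ has no inputs, and every edge leaving $Y$ has its other end traced out. Therefore $X_W=c(W\cap Y)\,X_{W\sm Y}$, with a scalar $c(W\cap Y)$, and likewise for $W'$. Exchanging $W\cap Y$ with $W'\cap Y$ preserves $W\cup W'$ and $X_W\tr X_{W'}$, but reverses the sign. So these terms cancel.

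Group the remaining pairs $(W,W')$ by their restrictions to the vertices of the unit squares visited by the path. We call these vertices \emph{revealed}. There are at most $C^{\ell L}$ groups. Within a group the other vertices are unconstrained, so the group sums to $0$ or to $\pm X\tr X'$. Here $X$ and $X'$ are operators as in Lemma \ref{lem:wall}. They have $I$ on $Z_0$, either $I$ or $P_v-I$ at each revealed vertex, and $P_v$ elsewhere. By \eqref{eq:val} and \eqref{eq:gain}, and by Lemma \ref{lem:wall} with $A$ traced out,
\begin{equation}\label{eq:two}
\E\|X\|_{(b)}\le D^{(\lambda/2+C\eta r)L},\qquad \E|\tr X'|\le D^{C\eta rL}.
\end{equation}

Each edge of the path has its outer end in neither of $W,W'$, and its inner end in at least one. Hence, for one of $X$ and $X'$, at least $\ell L/2$ edges of the path belong to the wall of every labelling.

If this happens for $X'$, the second bound in \eqref{eq:two} improves by the factor $D^{-\ell L/8}$, since $2^6D^{-1/2}\le D^{-1/4}$. Suppose it happens for $X$. All switches are at distance at least $\ell L$ from the path, so these edges lie on loops, or on arcs longer than $2\eta rL$. Thus $\gamma_1+\gamma_2\ge\ell/2$, and by \eqref{eq:gain} the first bound improves by the same factor.

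By subadditivity of the square root and the Cauchy--Schwarz inequality,
\[
\E\|\Delta\|_{(b)}^{1/2}\le C^{\ell L}\,D^{(\lambda/4-\ell/16+C\eta r)L}\le D^{(-\ell/32+C\eta r)L}.
\]
For small $\eta$ this decays exponentially in $L$. Summing \eqref{eq:sqrt} over the $O(L^2)$ vertices of $Q$ proves \eqref{eq:lossless}.
\end{proof}

\section{Identification of the limit}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:flat}, only \eqref{eq:main} remains to be shown. Write $\M=\M(\Omega,A)$.

\step1{the upper bound}
Join the points of an optimal pairing by almost shortest polygonal paths, lying in $\Omega$ and in general position. They form the inner boundary of a polygonal set $E$ with $\partial E\cap\partial\Omega=A$. Proposition \ref{prop:ub} gives $\Su(\Omega,A)\le\M$.

\step2{a smooth calibration}
By Kantorovich duality there is a function $\phi_*$ that is $1$-Lipschitz for $d_\tau$, with $\phi_*(A)=\M$. Thus $\nabla\phi_*\in\K$ a.e.\ in $\Omega$. Fix a small $\delta>0$. Locally translate $(1-2\delta)\phi_*$ outwards, mollify, and patch with a partition of unity. We obtain $\phi\in C_c^\infty(\R^2)$ with
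\[
\nabla\phi\in(1-\delta)\K\ \text{ on }\overline\Omega,\qquad \phi(A)\ge(1-2\delta)\M-\delta .
\]

\step3{seams almost parallel to the flow}
Choose $h$ so small that $\nabla\phi$ oscillates by at most $\delta/4$ on sets of diameter $3h$. At every point there are two unit vectors $e$, at an angle bounded away from $0$ and $\pi$, with $|\nabla\phi\cdot e|\le\eta/8$. So any short step is a sum of two steps of comparable length in such directions. We can therefore replace each line of a square grid of mesh $h$ by a polygonal zigzag within distance $h/10$, along which the derivative of $\phi$ is at most $\eta/4$ in modulus.

Put the zigzags in general position. Their union meets $\overline\Omega$ in segments $\Sigma_1,\dots,\Sigma_N$, which touch one another and $\partial\Omega$ only at endpoints. They cut $\Omega$ into pieces of diameter less than $3h$.

Let $a$ be small, and then $r\ll a$. Along $\Sigma_i$, take a rectangle $R_i=R[0,m_i]$ as in Section \ref{s:fund}, leaving two end pieces of length between $3a$ and $4a$. Let $O$ be the union of the closed rectangles of half-width $r$ along the end pieces, and of the closed squares of side $2a$ centred at the endpoints. The perimeter of $O\cap\Omega$ is at most $CNa$.

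In coordinates adapted to $\Sigma_i$, modify $\phi$ to
\[
\tilde\phi(s,y):=\phi(s,y)-\chi(s)\,\zeta(y)\,\partial_y\phi(s,0).
\]
Here $\chi$ is a cut-off supported inside $\Sigma_i$, equal to $1$ except within distance $a$ of the endpoints. The function $\zeta$ is odd and continuous. It equals $y$ on $[0,r]$, is affine on $[r,\sqrt r]$, and vanishes beyond $\sqrt r$. For small $r$ these modifications have disjoint supports in $\Omega$, so $\tilde\phi(A)=\phi(A)$.

As $r\to0$, we have $\partial_s\tilde\phi=\partial_s\phi+O(r)$ near $\Sigma_i$, and $\partial_y\tilde\phi=O(r)$ on $R_i$. So $\tilde\phi$ satisfies the hypotheses of Proposition \ref{prop:fund} along every $R_i$. Outside $O\cup\bigcup_iR_i$ we have $|\nabla\tilde\phi-\nabla\phi|=O(\sqrt r)\le\delta/4$.

\step4{the lower bound}
Remove from $\Omega$ the set $O$, all the $R_i$, and any $0$-admissible family of tents along each $R_i$. The resulting set has connected complement, so its components are simply connected. By Corollary \ref{cor:near} it carries $\tilde\phi$.

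Apply Proposition \ref{prop:fund} to $R_1$, for every choice of tents along $R_2,\dots,R_N$. Then apply it to $R_2$, and so on. We find that $\Omega\sm O$ carries $\tilde\phi$ with defect $CNr$. By Remark \ref{rem:carry},
\[
\Sl(\Omega,A)\ge\phi(A)-CN(r+a).
\]
Let $r\to0$, then $a\to0$, and finally $\delta\to0$.
\end{proof}

\section{Monitored circuits}\label{s:mon}

Let time run in the direction $(1,1)$. At each vertex place an independent Haar unitary gate, from the left and lower edges to the right and upper ones. This is the brickwork circuit. Measure each edge in the computational basis, independently with probability $p$. We keep the gates in $\Omega_L$, purify each incoming leg by a reference qudit, and sample the outcomes by the Born rule. This gives a pure state on all the legs of $\Omega_L$.

The model fits Section \ref{s:setting} after two changes. First, $\xi_v$ is the normalised Choi vector of a Haar unitary. Second, each edge independently carries $\Phi$ with probability $1-p$, and otherwise a product vector $|ii\rangle$ with $i$ uniform. In the latter case we call the edge \emph{broken}. The expectation $\E$ now includes the edge states, and the density $\|\psi_V\|^2$ reproduces the Born probabilities.

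\begin{theorem}[Entanglement membrane]\label{thm:mon}
There are absolute constants $D_1$ and $p_1>0$ such that the following holds for $D\ge D_1$ and $0\le p\le p_1$. For the monitored circuit, \eqref{eq:cell} defines a norm $\tau$ with $\frac12|\cdot|_1\le\tau\le|\cdot|_1$. For every simple polygon $\Omega$ and boundary region $A$, \eqref{eq:main} holds, and $S_L(A)/L\to\M(\Omega,A)$ in $L^1$ of the Born law.
\end{theorem}

\begin{proof}
Apart from Lemma \ref{lem:wall}, the proof of \eqref{eq:main} used only independence, translation invariance, the dimension of the edges, and the relations $\E P_v=I$ and $0\le P_v\le nI$. All of these still hold. So it suffices to adapt that lemma.

\step1{the gates}
Expand $X$ in products of orthonormal operator bases of the input and output spaces of $v$, each containing a multiple of the identity. Schur orthogonality for the adjoint representation gives
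\[
\E\|\tr_v((P_v-I)X)\|_2^2\le\tfrac n{n-1}\|X\|_2^2 .
\]
Thus \eqref{eq:one} holds with $2\|X\|_2$ in place of $\|X\|_2$. This costs a factor $2$ for each opened vertex outside $Z_0$.

\step2{the broken edges}
A broken wall edge loses its factor $D^{-1/2}$. Fix a small absolute $\theta>0$. There are at most $C^N$ $*$-connected sets of $N$ vertices through a given point. Each touches more than $\theta N$ broken edges with probability at most $2^{4N}p^{\theta N}$. Hence, for small $p_1$ and with probability tending to $1$, every $*$-connected set of $N$ vertices in $Z$ touches at most $\theta N+4(\ln L)^2$ broken internal edges and free legs. The complementary event contributes $o(1)$ to $\E\|\rho_T\|_{(b)}$, because it has the same probability under the Born law.

In our applications the free labels have boundedly many switches, and they all vanish when $Z_0\ne\emptyset$. Consider a leaf in the proof of Lemma \ref{lem:wall}. Every wall edge touches an opened vertex outside $Z_0$. Each such vertex is $*$-connected, through vertices of the same kind, to a vertex with an input, a revealed vertex, or a switch of the free labels. So the wall edges all touch a set with boundedly many $*$-components and at most $k'+6|\Gamma_u|$ vertices. Here $k'$ counts the inputs and the revealed vertices.

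Lemma \ref{lem:wall} therefore holds with $2^{k+6|\Gamma_u|}$ replaced by $(4D^{\theta/2})^{k'+6|\Gamma_u|}D^{o(L)}$. This replaces $\e$ by $2\e+\theta/2$, and the bound $40rL$ on $k$ by the bound $41rL$ on $k'$. All the estimates persist when $\theta$ is small and $D_1$ is large.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

We prove two lemmas for general sequences of random vectors. The first is a form of the spectral strong subadditivity of \cite{BD}.

\begin{lemma}\label{lem:ssa}
For any subsystems $T$ and $T'$,
\[
\Sl(T)+\Su(T')\ge\Sl(T\cup T')+\Sl(T\cap T').
\]
\end{lemma}

\begin{proof}
Denote $T\sm T'$, $T\cap T'$, $T'\sm T$ and the remaining system by $1,2,3,4$. Take $a<\Sl(4)$, $b<\Sl(2)$ and $c>\Su(23)$. Normalise each realisation of $\psi$. Let $\Pi_4$ and $\Pi_2$ be the truncations at levels $a$ and $b$. Let $\Pi_{23}$ project on the eigenvalues of $\rho_{23}$ that are at least $D^{-cL}$. Then $\tilde\psi:=\Pi_2\Pi_{23}\Pi_4\psi\approx\psi$, and
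\[
\tilde\rho_{123}\le D^{-aL}\,I_1\otimes\Pi_2\Pi_{23}\Pi_2\le D^{(c-a)L}\,I_1\otimes\Pi_2\rho_{23}\Pi_2 .
\]
Tracing out $3$ gives $\|\tilde\rho_{12}\|_\infty\le D^{(c-a-b)L}$. Hence $\Sl(T)\ge a+b-c$.
\end{proof}

The second lemma gives simultaneous smoothing when the lower bounds are additive.

\begin{lemma}\label{lem:smooth}
Let $\psi$ live on $A$, $B$ and a fixed number of blocks. Let $g_i$ be real numbers, and write $g(U):=\sum_{i\in U}g_i$. Suppose that $\Sl(A\cup U)\ge F+g(U)$ for every set $U$ of blocks. Then for every $\delta>0$ there is $\tilde\psi\approx\psi$, which is a function of $\psi$ with $\|\tilde\psi\|\le\|\psi\|$, such that for large $L$ and all $U$
\[
\|\tilde\rho_{A\cup U}\|_\infty\le D^{-(F+g(U)-\delta)L}\|\psi\|^2 .
\]
\end{lemma}

\begin{proof}
Give block $i$ one half of a maximally entangled pair of rank $\lceil D^{|g_i|L}\rceil$. Give the other half to $A$ if $g_i>0$, and to $B$ otherwise. Let $\chi$ be the product of these pairs, and put $g^+:=\sum_i\max\{g_i,0\}$. Across the cut $A\cup U$, the vector $\chi$ has flat spectrum and Schmidt rank $N_U=D^{(g^+-g(U))L+o(L)}$. So for $\psi\otimes\chi$ all these cuts have $\Sl\ge F+g^+$.

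Now measure the enlarged blocks one by one, with independent Haar vectors. Measuring a block $v$ leaves any subsystem $T$ not containing it with lower rate at least $\min\{\Sl(T),\Sl(T\cup v)\}$. To see this, truncate $T$ and the complement of $T\cup v$, and apply \eqref{eq:one} and \eqref{eq:kf}. Thus, if $M_\xi$ denotes the whole measurement, $\psi_\xi:=M_\xi(\psi\otimes\chi)$ has $\Sl(A)\ge F+g^+$.

Let $\vartheta_\xi$ be the truncation of $\psi_\xi/\|\psi_\xi\|$ at level $b:=F+g^+-\delta/2$. Define an operator $\Lambda$ on the original space by
\[
\langle w,\Lambda w\rangle:=\E_\xi\,|\langle\vartheta_\xi,M_\xi(w\otimes\chi)\rangle|^2 .
\]
Then $0\le\Lambda\le I$ and $\E\langle\psi,\Lambda\psi\rangle\to1$. Hence $\tilde\psi:=\Lambda\psi\approx\psi$.

Let $w$ be a unit vector that is a product across the cut $A\cup U$. Then $M_\xi(w\otimes\chi)$ has Schmidt rank at most $N_U$, so $\langle w,\Lambda w\rangle\le N_UD^{-bL}$. It follows that $|\langle w,\tilde\psi\rangle|^2\le N_UD^{-bL}\|\psi\|^2$. The supremum of the left-hand side over such $w$ is $\|\tilde\rho_{A\cup U}\|_\infty$.
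\end{proof}

\end{document}
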